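# On a classical correspondence between K3 surfaces modulo primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth intersection of three quadrics in $\mathbb P^5$, and $Y$ the double plane of its net of quadrics. Over $\mathbb C$, Madonna and Nikulin found a condition on the Picard lattice which implies $Y\cong X$, and which is necessary for general $X$ of Picard number at most 2. We show that over $\overline{\mathbb F}_p$, $p$ odd, it is necessary and sufficient for every $X$. We also show that every $X$ over a number field satisfies it modulo infinitely many primes. More generally, a K3 surface over a number field becomes isomorphic, modulo infinitely many primes, to any given two-dimensional moduli space of sheaves of positive rank on it.

## 0. Introduction

A smooth intersection $X$ of three quadrics in $\mathbb P^5$ is a K3 surface with a polarization $H$ of degree 8. The singular quadrics through $X$ form a plane sextic. The double plane branched along it has a K3 surface $Y$ as minimal model. By Mukai [Mu], $Y$ is the moduli space $M_X(v)$ of sheaves with Mukai vector $v=(2,H,2)$.

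Madonna and Nikulin [MN1] proved over $\mathbb C$ that $Y\cong X$ if the Picard lattice $N(X)$ contains an element $h_1$ with
$$
h_1^2=\pm4,\qquad h_1\cdot H\equiv0 \bmod 2,\qquad \det[H,h_1]_{\rm pr}\ \text{odd}. \tag{0.1}
$$
They proved the converse if $\rho(X)=1$, and if $\rho(X)=2$ and $X$ is general. Condition (0.1) defines infinitely many divisors in moduli. They are labelled by the set $\mathcal D=\mathcal D_+\cup\mathcal D_-$ of those $d\equiv1\bmod 8$ for which $a^2-db^2=\pm8$ is solvable. These results were extended to all primitive isotropic Mukai vectors in [N1], and the isomorphisms were made explicit in [MN2]. Generators for the self-correspondences in any Picard number were given in [N2]. All this concerns complex surfaces. We consider two arithmetic questions.

**Question 1.** *When is $Y\cong X$ over $\overline{\mathbb F}_p$?*

**Question 2.** *Let $X$ be defined over a number field. Are the reductions of $X$ and $Y$ isomorphic at infinitely many primes, even if $Y\not\cong X$?*

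**Theorem 1.** *Let $X$ be a smooth intersection of three quadrics in $\mathbb P^5$ over an algebraically closed field $k$ of characteristic different from 2. Then (0.1) implies $Y\cong X$. If $k=\overline{\mathbb F}_p$, then $Y\cong X$ if and only if (0.1) holds.*

Thus over $\overline{\mathbb F}_p$ the criterion needs neither the bound on the Picard number nor the generality of $X$.

For a finite place $w$ of good reduction, we write $X_{\bar w}$ for the reduction of $X$ over the algebraic closure of the residue field.

**Theorem 2.** *Let $X$ and $Y$ be K3 surfaces over a number field $K$. Assume that $Y\cong M_X(v)$ over $\overline K$, where $v$ is a primitive isotropic Mukai vector of positive rank. Then $Y_{\bar w}\cong X_{\bar w}$ for infinitely many places $w$.*

In particular: *every smooth intersection of three quadrics in $\mathbb P^5$ over a number field is isomorphic to its double plane modulo infinitely many primes.* By the theorem of Mukai and Orlov [Hu, Ch. 16], *the same holds for any two derived equivalent K3 surfaces over a number field.* Nothing is assumed about the Picard number or about bad reduction.

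The closest earlier result is due to Frei, Hassett and Várilly-Alvarado [FHV]. For very general $X$, they show that $X$ and $M_X(v)$ become derived equivalent at a set of places of positive density. See also Maulik and Tayou [MT]. Isomorphism is much more restrictive. In the classical case with Picard number 2, derived equivalence holds for every odd determinant $-d$, while isomorphism requires $d\in\mathcal D$.

Shankar, Shankar, Tang and Tayou [SSTT], and Tayou [T], proved that the Picard number jumps at infinitely many places. At finite places they average over the discriminants in a square class. But $\mathcal D$ has density zero in every square class, since its elements have no prime divisor $\equiv5\bmod8$. We therefore prove a result for very thin sets of discriminants (Theorem 2.1.1).

The general plan, to compare a global height with finitely many local contributions, is that of Charles [Ch] and [SSTT]. Degenerating Kuga–Satake varieties were used for this purpose in [T]. Bounding periods from below through equations of Noether–Lefschetz divisors is an idea of Lairez and Sertöz [LS]. We bound the height from below by supersingular reductions of one auxiliary surface, in the spirit of Gross and Zagier, and we replace the averaging by a gap argument. The proof of Theorem 1 combines [IIK] with the spinor norm method of Eichler and Kneser.

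## 1. Preliminary notations and results

### 1.1. Some notations

The Picard lattice $N(X)$ is always taken over an algebraically closed field. We write $[H,D]$ for the lattice spanned by $H$ and $D$, and $[H,D]_{\rm pr}$ for its primitive closure. The number $\gamma(H)\ge0$ is defined by $H\cdot N(X)=\gamma(H)\mathbb Z$. The even unimodular hyperbolic plane is $U$. The notations $A\ll B$ and $A=O(B)$ have the same meaning.

### 1.2. Vectors of a given square

We use the asymptotic formula of the circle method ([HB, Theorem 4], [Ma]). Fix a lattice of rank $m\ge5$, a residue class in it, and a bounded region with piecewise smooth boundary. The number of vectors $\lambda$ in this class with $\lambda^2=-a$ and $\lambda/\sqrt a$ in the region is
$$
(\sigma_\infty\,\mathfrak S(a)+o(1))\,a^{m/2-1}. \tag{1.2.1}
$$
Here $\sigma_\infty$ is the measure of the region on the quadric $\lambda^2=-1$, and $\mathfrak S(a)$ is the product of the local densities.

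**Lemma 1.2.1.** *Let $\Lambda$ be a lattice of rank 21 with a Euclidean norm, and let $R(a)$ be the set of $\lambda\in\Lambda$ with $\lambda^2=-a$ and $|\lambda|\le C\sqrt a$. Let $\phi$ be a non-zero homomorphism from $\Lambda$ to $\mathbb C$ or to $\overline{\mathbb Q}_p$. In the second case assume that $\Lambda$ is definite.*

*(a) $\#R(a)\ll a^{19/2}$.*

*(b) The number of $\lambda\in R(a)$ with $|\phi(\lambda)|\le\eta\sqrt a$ in the first case, or $|\phi(\lambda)|\le\eta$ in the second, is at most $(\varepsilon(\eta)+o(1))a^{19/2}$. Here $\varepsilon(\eta)\to0$ as $\eta\to0$.*

*(c) A rational hyperplane contains $O_\epsilon(a^{37/4+\epsilon})$ elements of $R(a)$, uniformly in the hyperplane.*

*Proof.* For a lattice of rank 21 and determinant $\pm b$, a normalized Gauss sum modulo $q$ is $\ll\min(1,b^{1/2}q^{-21/2})$. Hence $\mathfrak S(a)$ is bounded, and (1.2.1) gives (a). It also gives the complex case of (b), because $\phi=0$ has measure zero on the quadric.

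In the $p$-adic case, $|\phi|\le\eta$ defines a sublattice of finite index whose determinant $b$ tends to infinity as $\eta\to0$. For this sublattice
$$
\sigma_\infty\mathfrak S(a)\ll\sum_{q\ge1}\min(qb^{-1/2},\,q^{-19/2}),
$$
and the sum tends to zero.

In (c), the form has rank at least 19 on the hyperplane. So $\lambda^2=-a$ defines an absolutely irreducible quadric of dimension 19 in it. By Pila [P], such a quadric has $O_\epsilon(B^{18+1/2+\epsilon})$ integral points of size at most $B$, uniformly in its coefficients. ∎

### 1.3. Moduli of sheaves

Let $k$ be algebraically closed of characteristic different from 2. We use two known facts.

**(L)** In positive characteristic, a K3 surface lifts to characteristic zero together with any primitive sublattice of $N(X)$ of rank at most 10 which contains an ample class [LO, Appendix]. A surface of finite height lifts together with all of $N(X)$ [LM].

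**(S)** Consider two flat projective families over a discrete valuation ring, one of them smooth. Assume that the closed fibres are integral and birational to K3 surfaces. If the generic fibres are birational, then so are the closed fibres [MM].

Let $v=(r,H,s)$ be primitive, with $r\ge1$ and $H^2=2rs$. The space $M_X(v)$ is formed with a polarization $H'$ for which all semistable sheaves with Mukai vector $v$ are stable. Over $\mathbb C$ it is a K3 surface with $H^2=v^\perp/\mathbb Zv$ [Mu]. For a lifting of $(X,H,H')$, the relative moduli space [La] is smooth and projective. So $M_X(v)$ is also a K3 surface in positive characteristic.

**Lemma 1.3.1.** *We have $M_X(v)\cong X$ if some $D\in N(X)$ satisfies*
$$
s+H\cdot D+rD^2/2=\pm1. \tag{1.3.1}
$$

*Proof.* Over $\mathbb C$ we argue as in [MN2]. Multiplication by $e^D$ sends $v$ to $(r,H+rD,\pm1)$. Exchange $H^0$ and $H^4$, multiply by a suitable exponential, and exchange again. These Hodge isometries bring the vector to $\pm(0,0,1)$, so the Torelli theorem applies. In positive characteristic, lift $(X,H',H,D)$ by (L) and apply (S). ∎

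Now let $X$ be a smooth intersection of three quadrics. The class $H$ is primitive, since twice a class of square 2 is never very ample. No point of $X$ is singular on a quadric of the net. Hence these quadrics have corank at most 2, and the sextic is smooth at corank 1 and has a node at corank 2. Thus $Y$ is a K3 surface. The isomorphism $Y\cong M_X(2,H,2)$ is known over $\mathbb C$ (see [MN1, Sect. 2.1]), and it follows over $k$ from (L) and (S).

For $v=(2,H,2)$, condition (1.3.1) reads
$$
(H+2D)^2=\pm4\quad\text{for some }D\in N(X). \tag{1.3.2}
$$
This is equivalent to (0.1). Indeed, (1.3.2) forces $H\cdot D$ to be odd, so $h_1=H+2D$ satisfies (0.1). Conversely, under (0.1) the lattice $[H,h_1]_{\rm pr}$ reduces modulo 2 to a symplectic plane. The classes $H$ and $h_1$ are non-zero and orthogonal in it, hence equal.

This proves the first statement of Theorem 1.

## 2. General results on reductions which lie on Noether–Lefschetz divisors

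### 2.1. Formulation of general results

Let $H$ be a primitive polarization of degree $2n$, and fix $\mu\in\mathbb Z$. A divisor class $D$ has *type $d$* if
$$
D\cdot H=\mu,\qquad \mu^2-2nD^2=d>0.
$$
Then $d\equiv\mu^2\bmod4n$. To $D$ we attach the vector
$$
\lambda=2nD-\mu H,\qquad \lambda\cdot H=0,\qquad\lambda^2=-2nd. \tag{2.1.1}
$$

**Theorem 2.1.1.** *Let $(X,H)$ be a primitively polarized K3 surface of degree $2n$ over a number field $K$. Let $\Delta$ be a set of positive integers congruent to $\mu^2$ modulo $4n$, which meets $[t,t^2]$ for all large $t$. Then, for infinitely many places $w$, the lattice $N(X_{\bar w})$ contains a class of some type $d\in\Delta$.*

*Proof of Theorem 2 from Theorem 2.1.1.* We may enlarge $K$. After tensoring with a line bundle, the first Chern class of $v$ is $cH$, with $c\geq 1$ and $H$ primitive and ample. Write $c=ab$, where $a$ collects the primes dividing the rank. Since $v$ is primitive and isotropic,
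$$
v=(a^2r,\,abH,\,b^2s),\qquad H^2=2rs,\qquad (a,b)=(a,s)=(b,r)=1.
$$
Under these conditions $M_X(v)\cong M_X(r,H,s)$ over $\overline K$: this is the isomorphism $\nu(a,b)$ of [MN2]. Therefore $Y_{\bar w}\cong M_{X_{\bar w}}(r,H,s)$ for almost all $w$.

Put $n=rs$ and $\mu=1-s$, and let $\Delta$ consist of the numbers
$$
d_j=(\mu+2nj)^2+8nsj,\qquad j\ge1.
$$
If $D$ has type $d_j$, then $D'=D+jH$ has $H\cdot D'=\mu+2nj$ and $D'^2=-4sj$. Hence $s+H\cdot D'+rD'^2/2=1$, and Lemma 1.3.1 applies. ∎

The rest of Section 2 proves Theorem 2.1.1. We enlarge $K$ finitely many times. All constants are independent of $d$.

### 2.2. Equations of the divisors

Let $\mathcal M$ be a geometrically connected fine moduli space of polarized K3 surfaces of degree $2n$ with level structure. Let $x\in\mathcal M(K)$ represent $X$. The variety $\mathcal M$ is smooth of dimension 19, and $\mathcal M(\mathbb C)$ is Zariski open in an arithmetic quotient $\Gamma\backslash\Omega$ (see [Hu, Ch. 5, 6], [MP1]).

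Let $Z_d\subset\mathcal M$ be the reduced divisor of surfaces with a class of type $d$. The pairs $(y,D)$, with $D$ of type $d$ on $X_y$, form a smooth scheme which is finite and unramified over $\mathcal M$. Let $\omega$ be a local generator of the bundle of 2-forms. The branch of $Z_d$ at $(y,D)$ has the equation
$$
\lambda\cdot\omega=0, \tag{2.2.1}
$$
where $\lambda$ is extended horizontally for the Gauss–Manin connection.

If $x\in Z_d$ for some $d\in\Delta$, the theorem is trivial. So *we assume that $x\notin Z_d$ for all $d\in\Delta$.*

**Lemma 2.2.1.** *There is a point $x_0\in\mathcal M(\overline K)$ whose surface $X_0$ has Picard number 20 and has $\gg d^{17/2}$ classes of type $d$, for all large $d\equiv\mu^2\bmod4n$. There is a finite set $\Xi\subset\mathcal M(\overline K)$, containing $x_0$, which meets every geometric component of every $Z_d$.*

*Proof.* The lattice $H^\perp$ in the K3 lattice contains $U\oplus U$. Choose two vectors in it which are congruent modulo $2n$ to the standard basis of one copy of $U$, and which span a plane close to a given positive plane. In this way we find $x_0\in\mathcal M$ with $\rho(X_0)=20$ and $\det N(X_0)$ prime to $2n$. Such a point is algebraic.

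Here $\gamma(H)=1$. So for each $\mu'$ the classes with $D\cdot H=\mu'$ form a coset of the definite lattice $K_0=H^\perp_{N(X_0)}$ of rank 19. The discriminant group of $K_0$ has at most three generators, so every $K_0\otimes\mathbb Z_\ell$ splits off a hyperbolic plane. Hence the product of local densities in (1.2.1) is bounded below, even if $[H,D]$ is required to be primitive. This gives the first statement, for every $\mu'$ and with $[H,D]$ primitive.

By Eichler's criterion, an irreducible Noether–Lefschetz divisor in the moduli space without level structure is determined by the primitive lattice $[H,D]$ with its vector $H$. So all but finitely many of these divisors contain $(X_0,H)$. Take for $\Xi$ all points of $\mathcal M$ over $(X_0,H)$, and one point on each component over the remaining divisors. ∎

We assume that the points of $\Xi$ and their Picard lattices are defined over $K$.

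Let $\overline{\mathcal M}$ be a smooth projective compactification. By Kazhdan's theorem, $\Gamma$ has finite abelianization. So $\overline{\mathcal M}$ has irregularity zero, and its geometric Picard group is finitely generated. Choose very ample generators $E_i$ which avoid $x$ and $\Xi$.

The volumes of Heegner divisors are Fourier coefficients of an Eisenstein series of weight $21/2$ [Ku]. Thus $Z_d$ has degree $O(d^{19/2})$ in a Baily–Borel embedding. By a generic projection, it lies on a hypersurface of this degree which does not contain $\mathcal M$. So its closure in $\overline{\mathcal M}$ also has degree $O(d^{19/2})$, and it is linearly equivalent to $\sum a_iE_i$ with $a_i=O(d^{19/2})$.

Remove from $\overline{\mathcal M}$ a sufficiently ample divisor $E\ge\sum E_i$ which contains the boundary and avoids $x$ and $\Xi$. We obtain an affine variety $\mathcal M^0\subset\mathbb A^N$. We can choose $E$ so that $\mathcal M^0$ has étale coordinates $z_1,\dots,z_{19}$ and a global generator $\omega$. The linear equivalence gives *a function $F_d$ on $\mathcal M^0$, defined over $K$, whose divisor is $Z_d\cap\mathcal M^0$ and which is a polynomial of degree at most*
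$$
k_d=\lceil C_0\,d^{19/2}\rceil .
$$

Let $S$ be a finite set of places which contains the archimedean places, the ramified places, and the divisors of $2n\det N(X_0)$. We take $S$ so large that the following hold outside $S$:

- the closure $\mathfrak M$ of $\mathcal M^0$ in affine space is smooth, with geometrically irreducible fibres and étale coordinates $z_i$;
- the universal family extends, with $\omega$, to a versal family of polarized K3 surfaces over $\mathfrak M$;
- $x$ and the points of $\Xi$ are integral.

### 2.3. The divisors near $x$

Fix $w\in S$. Let $V$ be the primitive de Rham cohomology of $X$ over $\overline K_w$. Near $x$ the Gauss–Manin connection is analytically trivial, and the period map to the quadric in $\mathbb P(V)$ is a local isomorphism. So we can rescale $\omega$ and choose analytic coordinates $t$, centred at $x$, such that
$$
\omega(t)=e+t-q(t)f,\qquad q(t)=t_1t_2+\dots+t_{17}t_{18}+t_{19}^2 .
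$$
Here $e,f$ is a hyperbolic pair in $V$, and $t\in\langle e,f\rangle^\perp$. For $\lambda\in V$ put $g_\lambda(t)=\lambda\cdot\omega(t)$. This is a polynomial of degree at most 2 which depends linearly on $\lambda$.

Let $B_w$ be a small closed polydisc $\max|t_i|\le r_w$. Let $\Sigma_w(d)\subset V$ be the set of parallel transports of the vectors (2.1.1), for all classes of type $d$ at all points of $B_w$.

**Proposition 2.3.1.** *If $B_w$ is small enough, the following hold for all $d$.*

*(a) The sets $\Sigma_w(d)$ lie in one finitely generated group $\Lambda_w\subset V$ of rank at most 21, on which the form is rational and non-degenerate. It is negative definite if $w$ is finite. For $\lambda\in\Sigma_w(d)$ we have $|\lambda|\ll\sqrt d$ in a Euclidean norm on $\Lambda_w$.*

*(b) $Z_d\cap B_w$ is the union of the zero sets of the $g_\lambda$ with $\lambda\in\Sigma_w(d)$.*

*Proof.* For archimedean $w$, let $\Lambda_w$ be the primitive integral cohomology. The form is negative definite on the real vectors orthogonal to $\omega(t)$, uniformly for $t\in B_w$. This gives (a), and (b) is the Lefschetz theorem on $(1,1)$-classes.

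Now let $w$ divide $p$. Let $\Lambda_w$ be generated by all the $\Sigma_w(d)$. For (a), it suffices to find an integer $a>0$ such that
$$
-a\lambda^2\ \text{ is a positive integer for every non-zero }\lambda\in\Lambda_w. \tag{2.3.1}
$$
Indeed, $\mathbb Z$-independent elements then have a non-degenerate Gram matrix, so the rank is at most 21. The bound on denominators gives finite generation.

We use the Kuga–Satake construction (see [MP1]). After a finite étale cover, a finite extension of $K_w$ and an isogeny, it gives a principally polarized abelian scheme $A$ of some dimension $g$, with a level structure prime to $p$. It also gives a horizontal embedding $\kappa$ of primitive cohomology into $\operatorname{End}H^1_{\rm dR}(A)$. After multiplication by an integer, $\kappa$ sends divisor classes orthogonal to $H$ to Rosati-symmetric endomorphisms, and $\kappa(\lambda)^2=-b\lambda^2$ for a fixed integer $b>0$.

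Let $\mathcal O$ be the ring of integers of the extended field, with uniformizer $\pi$. Put $R=\mathcal O[[t_1/\pi^j,\dots,t_{19}/\pi^j]]$. The moduli point of $A_x$ extends to an $\mathcal O$-point of a toroidal compactification of the moduli space of abelian varieties [FC]. For large $j$, the moduli map therefore extends to $\operatorname{Spec}R$ and is constant modulo $\pi$. Thus $A$ extends to a semi-abelian scheme over $R$ which is abelian over $R[1/p]$.

By [FC, Ch. II, III], after a further finite extension $A$ is uniformized by a polarized 1-motive $u:P\to G(R[1/p])$. Here $P$ is a free abelian group, and $G$ is an extension over $R$ of an abelian scheme $J$ by a split torus $T$. Since $R[1/p]^\times=R^\times\pi^{\mathbb Z}$, we can write, following Raynaud [R],
$$
u=u^\circ\pi^\beta,\qquad u^\circ:P\to G(R),\qquad\beta:P\to X_*(T).
$$
Let $M$ be the 1-motive $u^\circ$ over $R$, and $M_0$ its geometric closed fibre.

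The bundle $H^1_{\rm dR}(A)$ with its connection is the de Rham realization of $u$. This identification is functorial and commutes with passage to fibres [MP2, Sect. 1]. The realization of the constant Kummer motive $\pi^\beta$ splits canonically and horizontally, because $d\log\pi=0$. So $H^1_{\rm dR}(A)$ is also the realization of $M$, that is, the value of its Dieudonné crystal [ABV]. On a smaller polydisc $B_w$, the horizontal sections are therefore identified with the crystalline realization of $M_0$, tensored with $\overline K_w$ (see [BO]).

For $y\in B_w$, an endomorphism of $A_y$ acts on $P$ and $G_y$ and commutes with $u$. Taking valuations, we see that it commutes with $\beta$, hence with $u^\circ$. So it specializes to an endomorphism of $M_0$, whose crystalline realization is its parallel transport. If it is symmetric, then its components on $P$, $T$ and $J_0$ are symmetric for the monodromy pairing and the induced polarization. These are positive and independent of $y$.

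By additivity, for every $\lambda\in\Lambda_w$ the operator $\kappa(\lambda)$ is the realization of some $\psi\in\operatorname{End}M_0$ with symmetric components. Taking traces, we get
$$
-2gb\,\lambda^2=\operatorname{tr}\psi_P^2+\operatorname{tr}\psi_T^2+\operatorname{tr}\psi_J^2 .
$$
The right side is a non-negative integer. If it is zero, all three components vanish. Then $\psi=0$, since $\operatorname{Hom}(J_0,T)=0$, and so $\lambda=0$. This proves (2.3.1).

For (b), one inclusion is (2.2.1). For the other, let $\lambda\in\Sigma_w(d)$. Rescale $B_w$ to the unit polydisc, and $g_\lambda$ to have Gauss norm 1. The reduction of $g_\lambda$ is not constant, because $g_\lambda$ has a zero. Its quadratic part is a multiple of $q$, so it is absolutely irreducible. Hence $g_\lambda$ is prime in the Tate algebra. By (2.2.1), $g_\lambda$ divides $F_d$ in the completed local ring at one of its zeros. So it divides $F_d$ in the Tate algebra. ∎

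**Lemma 2.3.2.** *For two closed polydiscs $B,B'\subset\mathcal M^0(\overline K_w)$ there is a constant $C$ such that $\sup_{B'}|F|\le C^j\sup_B|F|$ for all polynomials $F$ over $K$ of degree at most $j$.*

*Proof.* Let $w$ be archimedean, and measure $F$ as a section of $\mathcal O(jE)$ in the Fubini–Study metric. The functions $j^{-1}\log|F|$ are plurisubharmonic with respect to a fixed Kähler form on the connected manifold $\overline{\mathcal M}(\mathbb C)$. Such functions with supremum 0 form a compact set in $L^1$. This gives the claim.

Let $w$ be finite. We may replace $B$ by a smaller set and $B'$ by a larger one, each the intersection of $\mathcal M^0$ with a ball in $\mathbb A^N$. The supremum norms on these sets are maxima of finitely many absolute values, given by components of closed fibres of normal models. By de Jong [dJ], all these absolute values come from components $W_i$ of the closed fibre of one projective strictly semistable alteration. We may take this fibre to be connected.

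On this alteration, $\operatorname{div}F+jE$ is $\sum a_iW_i$ plus an effective horizontal divisor. Intersecting with $W_i\cdot L^{18}$, for $L$ ample, gives
$$
\sum_{l\ne i}(a_l-a_i)\,W_l\cdot W_i\cdot L^{18}\le Cj .
$$
The left sides add up to zero, so each is $O(j)$. The dual graph is connected, so $a_l-a_i=O(j)$ for all $l,i$. This gives the claim. ∎

For $w\in S$, let $\|F\|_w=\sup_{B_w}|F|_w$. For $w\notin S$, let $\|F\|_w$ be the absolute value given by the order of vanishing along the fibre of $\mathfrak M$. If $F(x)\ne0$, put
$$
\delta_w(F)=\log\frac{\|F\|_w}{|F(x)|_w}\ \ge 0 .
$$
For $d\in\Delta$ and $\lambda\in\Sigma_w(d)$ we have $g_\lambda(x)\ne0$, by Proposition 2.3.1(b).

**Lemma 2.3.3.** *For $w\in S$ and $d\in\Delta$,*
$$
\delta_w(F_d)\le\sum_{\lambda\in\Sigma_w(d)}\delta_w(g_\lambda)+O(k_d).
$$

*Proof.* The function $F_d$ is reduced, so it divides $\prod g_\lambda$ by Proposition 2.3.1(b). For finite $w$ this suffices, since $\delta_w$ is additive and non-negative on the Tate algebra.

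For archimedean $w$, Lemma 2.3.2 gives $u\in B_w$ with $|F_d(u/2)|\ge C^{-k_d}\|F_d\|_w$. On the unit disc, write $F_d(\tau u)$ as a Blaschke product with zeros $\tau_i$, times a function $\psi$ without zeros. Harnack's inequality for $\log(\|F_d\|_w/|\psi|)$, between $\tau=1/2$ and $\tau=0$, gives
$$
\delta_w(F_d)\le\sum_i\log|\tau_i|^{-1}+O(k_d).
$$
The $\tau_i$ occur, with multiplicities, among the zeros of $\prod g_\lambda(\tau u)$. Jensen's formula for each factor finishes the proof. ∎

### 2.4. Heights

Let $\nu_w=[K_w:\mathbb Q_w]/[K:\mathbb Q]$, and put $h(F)=\sum_w\nu_w\log\|F\|_w$. If $F(x)\neq0$, the product formula gives
$$
h(F)=\sum_w\nu_w\,\delta_w(F). \tag{2.4.1}
$$

**Proposition 2.4.1.** *For large $d\in\Delta$ we have $h(F_d)\gg d^{19/2}\log d$.*

*Proof.* Expand $F_d$ at $x_0$ in the coordinates $z$, centred at $x_0$. Let $c\in K$ be a non-zero coefficient of the lowest homogeneous part. By Bézout's theorem, this part has degree $O(k_d)$. Cauchy's inequality and Lemma 2.3.2 give $|c|_w\le C^{k_d}\|F_d\|_w$ for $w\in S$. For $w\notin S$ we have $|c|_w\le\|F_d\|_w$. We improve the last bound at many places.

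Let $p\le\sqrt d$ be a prime which does not divide $d$, lies below no place of $S$, and is inert in $\mathbb Q(\sqrt{\det N(X_0)})$. Let $w$ divide $p$. With finitely many exceptions for $p$, the reduction of $X_0$ at $w$ has Picard number 22 [Sh]. Its Picard lattice is $p$-elementary [Hu, Ch. 17]. So the orthogonal complement $L$ of $N(X_0)$ in it is a definite lattice of rank 2 and determinant $O(p^2)$.

There are $\gg d/p$ non-zero vectors $l\in L$ with $-2nl^2\le d/2$. For each of them, Lemma 2.2.1 gives $\gg d^{17/2}$ classes $D_0\in N(X_0)$ of type $d+2nl^2$. Thus the reduction has $\gg d^{19/2}/p$ classes $D=D_0+l$ of type $d$ which are not in $N(X_0)$.

The locus to which such a class deforms is defined by one element $f_D$ of the maximal ideal of $W(\overline{\mathbb F}_p)[[z]]$ [De]. These elements have four properties.

1. Since $p\nmid\lambda^2$, the class of $\lambda$ in $H^1(\Omega^1)$ is non-zero. So $f_D$ has a non-zero linear term modulo $p$. Hence $f_D$ is prime and defines a formally smooth scheme over $W(\overline{\mathbb F}_p)$.
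2. The generic point of this scheme lies over $Z_d$. So $f_D$ divides $F_d$, once $F_d$ is scaled to have $\|F_d\|_w=1$.
3. At a point of characteristic zero, the tangent space of this scheme is $\lambda^\perp$, which determines $\lambda$ up to sign. So at most two classes $D$ give the same prime.
4. The constant term of $f_D$ is divisible by $p$. It is not zero, since $D$ does not lift to $X_0$.

Lowest homogeneous parts are multiplicative. Therefore
$$
\log|c|_w\le\log\|F_d\|_w-c_1d^{19/2}\,\frac{\log p}{p},
$$
with a constant $c_1>0$. The product formula now gives
$$
h(F_d)\ge c_1d^{19/2}\sum_p\frac{\log p}{p}-O(d^{19/2}).
$$
The inert primes up to $\sqrt d$ contribute $\frac14\log d+O(1)$ to the sum. Those dividing $d$ contribute only $O(\log\log d)$. ∎

**Lemma 2.4.2.** *There is $A>0$ such that $\delta_w(g_\lambda)\le d^A$ for all $w\in S$, all large $d\in\Delta$ and all $\lambda\in\Sigma_w(d)$.*

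*Proof.* For each component $Z$ of $Z_d$, choose $\xi\in\Xi\cap Z$ and a branch $\lambda_Z\cdot\omega=0$ of $Z$ at $\xi$. There are $O(k_d)$ components, each of degree $O(k_d)$. Let $M$ be a sufficiently large constant multiple of $k_d^2$. By Bézout's theorem, a polynomial of degree at most $k_d$ vanishes on $Z$ as soon as it vanishes to order $M$ on this branch.

Consider the congruences
$$
P\equiv Q_Z\,(\lambda_Z\cdot\omega)\mod\mathfrak m_\xi^M,\qquad\text{one for each }Z .
$$
The unknowns are a polynomial $P$ of degree at most $k_d$ and truncated series $Q_Z$. This is a linear system over $K$ of size $d^{O(1)}$.

Its entries are Taylor coefficients, of order less than $M$, of monomials and of $\lambda_Z\cdot\omega$. The latter are the numbers $\lambda_Z\cdot(\nabla^\alpha\omega)(\xi)/\alpha!$, and $\lambda_Z$ has coordinates $O(\sqrt d)$ in a fixed basis of $N(X_\xi)$. Outside $S$, all entries become integral after multiplication by $M!$. At places of $S$ they are at most $C^M$, by convergence. So the system has logarithmic height $d^{O(1)}$.

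By Cramer's rule, the system has a basis of solutions of logarithmic height $d^{O(1)}$. Since $F_d$ gives a solution, some member of this basis has $P(x)\ne0$. This $P$ vanishes on $Z_d$, and (2.4.1) gives $\delta_w(P)\le d^{O(1)}$.

Now choose $u\in B_w$ with $|g_\lambda(u)|=\|g_\lambda\|_w$. The polynomial $g_\lambda(\tau u)$ has degree at most 2. If $\delta_w(g_\lambda)$ is large, it therefore has a root with $|\tau|\ll\exp(-\delta_w(g_\lambda)/2)$. By Proposition 2.3.1(b), $P(\tau u)=0$. Schwarz's lemma gives $|P(x)|_w\le2|\tau|\,\|P\|_w$. Hence $\delta_w(g_\lambda)\le2\delta_w(P)+O(1)$. ∎

### 2.5. Proof of Theorem 2.1.1

For $w\in S$, let $\phi_w(\lambda)=g_\lambda(x)$. This is a homomorphism $\Lambda_w\to\overline K_w$. Up to fixed factors, the coefficients of $g_\lambda$ are the coordinates of $\lambda$ in $V$. For $\lambda\in\Sigma_w(d)$ we therefore have
$$
\|g_\lambda\|_w\asymp\sqrt d\quad(w\text{ archimedean}),\qquad d^{-1/2}\ll\|g_\lambda\|_w\ll1\quad(w\text{ finite}). \tag{2.5.1}
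$$
The lower bounds come from $\lambda^2=-2nd$. In particular, $\delta_w(g_\lambda)=-\log|\phi_w(\lambda)|+O(\log d)$.

Call $d\in\Delta$ *regular at $w$* if $\delta_w(g_\lambda)\le d^{1/8}$ for all $\lambda\in\Sigma_w(d)$.

**Lemma 2.5.1.** *Infinitely many $d\in\Delta$ are regular at all $w\in S$.*

*Proof.* Let $J=21\,\#S+1$. Starting from a large $d_1\in\Delta$, choose $d_2,\dots,d_J\in\Delta$ with
$$
d_i^{8A+8}\le d_{i+1}\le d_i^{16A+16}.
$$
Then $\log d_J\ll\log d_1$.

Suppose that each $d_i$ fails to be regular at some place of $S$. Then 22 of them fail at the same place $w$. For each of these, choose $\lambda_i\in\Sigma_w(d_i)$ with $\delta_w(g_{\lambda_i})>d_i^{1/8}$. Since $\Lambda_w$ has rank at most 21, there is a non-trivial relation $\sum c_i\lambda_i=0$ with integers $|c_i|\le d_1^{O(1)}$.

Let $i$ be the least index with $c_i\neq0$, and apply $\phi_w$ to the relation. All other terms have larger indices, so
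$$
\delta_w(g_{\lambda_i})\ge d_{i+1}^{1/8}-O(\log d_1)>d_i^A .
$$
This contradicts Lemma 2.4.2. ∎

**Lemma 2.5.2.** *If $d\to\infty$ through elements of $\Delta$ which are regular at $w\in S$, then $\delta_w(F_d)=o(d^{19/2}\log d)$.*

*Proof.* By Lemma 2.3.3, it suffices to bound the sum of the $\delta_w(g_\lambda)$. We may assume that $\phi_w\neq0$, since otherwise the sum is empty. We may also assume that $\Lambda_w$ has rank 21, by adding a negative definite orthogonal summand on which $\phi_w=0$. After scaling the form to be integral, Lemma 1.2.1 applies. Fix $T>0$ and divide the terms into three groups.

The terms which are at most $T$ contribute $O(Td^{19/2})$, by Lemma 1.2.1(a).

The terms between $T$ and $30\log d$ contribute at most $(\varepsilon_T+o(1))d^{19/2}\log d$, by (2.5.1) and Lemma 1.2.1(b). Here $\varepsilon_T\to0$ as $T\to\infty$.

The remaining terms have $|\phi_w(\lambda)|\ll d^{-29}$. We claim that, for large $d$, these $\lambda$ lie in a rational hyperplane. Fix $\beta\in\Lambda_w$ with $\phi_w(\beta)\ne0$. If 21 of them were independent, Cramer's rule would give $c\beta=\sum c_i\lambda_i$, with integers $c\ne0$ and $c_i$ of size $O(d^{11})$. Then $|\phi_w(\beta)|\ll d^{-7}$, which is false for large $d$. So, by Lemma 1.2.1(c) and regularity, these terms contribute
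$$
O(d^{37/4+1/8+\epsilon})=o(d^{19/2}).
$$

Letting $d\to\infty$ and then $T\to\infty$ proves the lemma. ∎

Suppose now that Theorem 2.1.1 fails. Include in $S$, from the start, the finitely many places at which $X_{\bar w}$ has a class of some type $d\in\Delta$.

Let $w\notin S$ and $d\in\Delta$, and scale $F_d$ so that $\|F_d\|_w=1$. Locally over $w$, its divisor on $\mathfrak M$ is the closure of $Z_d$. If $\delta_w(F_d)>0$, then the reduction of $x$ lies in this closure, and a class of type $d$ specializes to $X_{\bar w}$. This is excluded, so $\delta_w(F_d)=0$.

By (2.4.1) and Lemmas 2.5.1 and 2.5.2, along an infinite sequence of $d\in\Delta$ we then have
$$
h(F_d)=\sum_{w\in S}\nu_w\,\delta_w(F_d)=o(d^{19/2}\log d).
$$
This contradicts Proposition 2.4.1. Theorems 2.1.1 and 2 are proved. ∎

## 3. The case of three quadrics

### 3.1. Local conditions

Let $X$ be a smooth intersection of three quadrics over $\overline{\mathbb F}_p$, with $p$ odd, and put $N=N(X)$. By the Tate conjecture [MP1], $\rho=\operatorname{rk}N$ is even, and either $\rho=22$ or $X$ has finite height. Put
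$$
m=\gcd\{(D\cdot H)^2-8D^2\ :\ D\in N\}.
$$
If $\gamma(H)=1$, then $m$ is odd. An odd prime $\ell$ divides $m$ exactly when the form on $N/\ell N$ has rank one.

**Lemma 3.1.1.** *Let $\rho\ge4$ and $\gamma(H)=1$. Assume that there is a sign $\eta$ such that $2\eta$ is a square modulo every prime divisor of $m$. Then (1.3.2) holds.*

*Proof.* An indefinite lattice of rank at least 4 represents every non-zero integer which it represents locally. Moreover, the local representations can be approximated at finitely many primes [Ca, Ch. 9, Theorem 1.5]. So it suffices to solve $(H+2D)^2=4\eta$ over each $\mathbb Z_\ell$.

For $\ell=2$, choose $D_0$ with $H\cdot D_0$ odd and put $D=tD_0$. The equation $2+t\,H\cdot D_0+t^2D_0^2=\eta$ is solvable by Hensel's lemma.

For odd $\ell$ we only need a vector of square $4\eta$. If $\ell\mid m$, a multiple of $H$ has this square. If $\ell\nmid m$, then $N\otimes\mathbb Z_\ell$ contains a unimodular plane, which represents all units. ∎

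If $\rho=22$, then $N$ is $p$-elementary and its discriminant group has at most 20 generators [Hu, Ch. 17]. Thus $\gamma(H)=m=1$, and (1.3.2) holds.

### 3.2. Proof of Theorem 1

It remains to assume that $X$ has finite height and $Y\cong X$, and to prove (1.3.2).

Lift $X$ with its Picard lattice to a surface $X'$ in characteristic zero, and let $Y'=M_{X'}(v)$, where $v=(2,H,2)$. Then $N(Y')$ has finite index in $N(Y)\cong N$, so $|\det N(Y')|\ge|\det N|$. If $\gamma(H)\neq1$, then $\det N(Y')=\frac14\det N$ by [MN1, Sect. 2.3]. Hence $\gamma(H)=1$.

So the moduli space $Y$ is fine, and the universal sheaf gives a derived equivalence [LO]. Composing it with $Y\cong X$ gives an autoequivalence of $X$. This induces an isometry $g$ of $\widetilde N=U\oplus N$ with $g(e)=v$, where $e=(0,0,1)$.

**Lemma 3.2.1.** *If $m>1$, then $g$ or $-g$ has odd order on the discriminant group of $\widetilde N$.*

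*Proof.* The autoequivalence acts by isometries on the $\ell$-adic Mukai lattices and on the Mukai crystal [BY]. For $\ell=p$ we use the $\mathbb Z_p$-lattice on which Frobenius acts as $p$. Since the height is finite, for every $\ell$ we obtain a unimodular lattice of even rank, which contains $\widetilde N\otimes\mathbb Z_\ell$ primitively. The orthogonal complement $T_\ell$ has even rank. Its discriminant group is equivariantly isomorphic to that of $\widetilde N\otimes\mathbb Z_\ell$.

The actions on all the $T_\ell$ come from one endomorphism $\psi$ of the transcendental motive, with $\psi\,{}^t\psi=1$. By [IIK], these endomorphisms form a finite-dimensional division algebra over $\mathbb Q$, on which transposition is a positive involution. So $\mathbb Q(\psi)$ is a field, and all conjugates of $\psi$ have absolute value 1. Also $\psi$ is an algebraic integer, since it preserves the $\ell$-adic and crystalline lattices. Thus $\psi$ is a root of unity.

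Let $\ell\mid m$. The radical of $T_\ell/\ell T_\ell$ has odd dimension $\rho-1$. The quotient by the radical is then a non-degenerate quadratic space of odd dimension, so $\psi$ has an eigenvalue $\pm1$ on it. Hence the cyclotomic polynomial of $\psi$ has a root $\pm1$ modulo $\ell$. It follows that the order of $\psi$ is $\ell^a$ or $2\ell^a$ with $a\geq 0$. So $\psi$ or $-\psi$ has odd order. ∎

If it is $-g$ that has odd order, replace $g$ by $-g\circ(-1_U\oplus1_N)$. Thus, for $m>1$, we may assume that *$g(e)=v$ and $g$ has odd order on the discriminant group.*

Let $\rho=2$. The discriminant group is cyclic of odd order $m$, so its isometries have order at most 2. Therefore $g$ acts trivially on it, and this is also true when $m=1$. Take a general complex K3 surface $X''$ with polarized Picard lattice $(N,H)$. Extended by the identity on the transcendental lattice, $g$ becomes a Hodge isometry of the Mukai lattice of $X''$. So $M_{X''}(v)\cong X''$. By [MN1, Corollary 3.1.9], $N$ satisfies (0.1).

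Let $\rho\ge4$. By Lemma 3.1.1 we may assume that $m>1$. Let $\theta$ be the spinor norm, normalized by $\theta(s_a)=a^2/2$ for the reflection $s_a$. An odd power of $g$ is trivial on the discriminant group, so it extends by the identity to an even unimodular lattice. Its spinor norm is therefore a unit at every prime. Hence $\theta(g)=\eta$ modulo squares, for a sign $\eta$.

Let $\ell\mid m$. The quotient of $\widetilde N/\ell\widetilde N$ by its radical is the ternary space $W=(U\oplus\mathbb ZH)\otimes\mathbb F_\ell$. Let $\bar g$ be the isometry induced on $W$. Lift it to a product $g_1$ of reflections in vectors of $(U\oplus\mathbb ZH)\otimes\mathbb Z_\ell$ whose squares are units.

The element $g_1^{-1}g$ is trivial on $W$. It has odd order on the radical, which is isomorphic to the $\ell$-torsion of the discriminant group. So it has odd order modulo $\ell$, and it is therefore a square in the profinite group $O(\widetilde N\otimes\mathbb Z_\ell)$. It follows that $\theta(\bar g)=\eta$ modulo squares in $\mathbb F_\ell$.

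On the other hand, $(v-e)^2=4$, and the reflection $s_{v-e}$ exchanges $e$ and $v$. Thus $s_{v-e}\bar g$ fixes $e$. The stabilizer of $e$ in $O(W)$ is generated by unipotent elements and by $s_H$, and $\theta(s_H)=4$. So $\theta(\bar g)=\theta(s_{v-e})=2$.

Hence $2\eta$ is a square modulo every prime $\ell\mid m$, and Lemma 3.1.1 finishes the proof. ∎

### 3.3. The set $\mathcal D_+\cap\mathcal D_-$

Madonna and Nikulin asked whether this set is infinite. It is: *it contains $17^{2j+1}$ for all $j\geq 0$.*

Indeed, the group $(\mathbb Z[\sqrt{17}]/17^j)^\times/(\mathbb Z/17^j)^\times$ has order $17^j$. The 17-adic logarithm shows that it is generated by $\epsilon=4+\sqrt{17}$. Since the order is odd, there are both even and odd $i$ with
$$
(5+\sqrt{17})\,\epsilon^i\in\mathbb Z+17^j\sqrt{17}\,\mathbb Z .
$$
The norm of this element is $8(-1)^i$, which proves the claim.

Theorem 2.1.1 applies with $n=4$, $\mu=1$ and $\Delta=\{17^{2j+1}\}$. So these divisors alone already contain infinitely many reductions of every smooth intersection of three quadrics over a number field.

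## 4. A general perspective

In Theorem 2 the places cannot be required to have positive density. As in Lemma 2.2.1, choose an intersection of three quadrics with $\rho(X)=20$ whose transcendental lattice contains a vector congruent to $H$ modulo 2. Then $\gamma(H)$ is even. At almost all primes which split in $\mathbb Q(\sqrt{\det N(X)})$, the Picard lattice does not change under reduction [Sh]. At these primes $Y_{\bar w}\not\cong X_{\bar w}$, by Theorem 1. If $K$ contains this quadratic field, the corresponding places have density one.

Three questions are left open here. The isomorphisms of Theorem 2 are obtained over the algebraic closure of the residue field, and we do not know whether infinitely many of them exist over the residue field itself. We give no estimate for the number of such places of bounded norm. Finally, Theorem 1 does not cover characteristic 2.
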